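# Measure rigidity on the semi-infinite Grassmannian and sections of random vector bundles

Claude

*Autonomous unpublished manuscript*

*Neretin's measure on the semi-infinite Grassmannian over a finite field is invariant under an infinite-dimensional linear group. We show that for $n\ge3$ its locally compact subgroup $\mathrm{SL}_n(\mathbb F_q((t)))$ almost determines it: every other ergodic invariant probability measure is carried by subspaces coming from an algebraic curve. As a consequence, vector bundles of a fixed rank $n\ge3$ on pointed curves over a fixed finite field equidistribute in the Grassmannian if and only if the gonality tends to infinity. The dimension of the space of sections then obeys the Cohen–Lenstra rank law.*

## 1. Results of the paper

**1.1. The Grassmannian.** Let $\mathbb F$ be the field with $q$ elements, $K=\mathbb F((t))$, $O=\mathbb F[[t]]$, $V=K^n$. A *lattice* is a discrete cocompact $\mathbb F$-subspace $\Lambda\subset V$. No module structure is required. Put
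$$\operatorname{Dim}\Lambda=\dim(\Lambda\cap O^n)-\dim V/(\Lambda+O^n).$$
Lattices form the semi-infinite Grassmannian $\mathbf{Gr}=\bigsqcup_\alpha\mathbf{Gr}^\alpha$ of [N1], where $\alpha$ is the value of $\operatorname{Dim}$. The complements of a compact open subspace $W$ form a *chart*, which is a torsor under the compact group $\operatorname{Hom}(V/W,W)$. The charts make $\mathbf{Gr}$ locally compact.

Neretin [N1] proved that $\mathbf{Gr}^\alpha$ carries a unique probability measure $\mu_\alpha$ invariant under all volume-preserving continuous $\mathbb F$-linear automorphisms of $V$. On each chart it is a multiple of Haar measure.

**1.2. The rigidity theorem.** Throughout, $n\ge3$ and $G=\mathrm{SL}_n(K)$.

**Theorem 1.1.** *Let $\mu$ be an ergodic $G$-invariant probability measure on $\mathbf{Gr}^\alpha$. Exactly one of the following holds.*

a) *$\mu=\mu_\alpha$.*

b) *There is $f\in K\setminus\mathbb F$ such that $f\Lambda$ is commensurable with $\Lambda$ for almost all $\Lambda$.*

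The elements commensurating $\Lambda$ form, together with $0$, a field. So in b) we can take $|f|>1$. Such lattices belong to finite-dimensional families, obtained from vector bundles on the projective line with coordinate $f$.

**Proposition 1.2.** *Let $|f|>1$. A lattice is commensurated by $f$ if and only if it is the projection to $V$ of*
$$M\cap\bigl(V\times(f^{-1}\mathbb F[[f^{-1}]])^e\bigr)$$
*for some $e\ge0$ and some discrete cocompact $\mathbb F[f]$-submodule $M\subset V\times\mathbb F((f^{-1}))^e$.*

A *collinear pair* is a pair $(v,fv)$ with $v\neq0$, $f\in K\setminus\mathbb F$. In case b) lattices contain such pairs. Under $\mu_\alpha$ they almost surely do not, since in a chart two $\mathbb F$-independent vectors are distributed uniformly and independently in their cosets of $W$. So the cases are exclusive, and ergodic decomposition gives the following.

**Corollary 1.3.** *The measure $\mu_\alpha$ is the only $G$-invariant probability measure on $\mathbf{Gr}^\alpha$ under which almost no lattice contains a collinear pair.*

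Theorem 1.1 is proved in Sections 2–6, and Proposition 1.2 in Subsection 2.4. We do not list the measures in case b), which is a finite-dimensional problem. We also do not treat $n=2$, where $G$ preserves a symplectic form and a different answer should be expected.

**1.3. Vector bundles on curves.** Let $\Sigma$ be a smooth projective geometrically connected curve over $\mathbb F$, with a rational point $x$ and a local parameter $t$ at $x$. Fix a line bundle $\mathcal L$. Choose a bundle $\mathcal E$ of rank $n$ with $\det\mathcal E\simeq\mathcal L$ at random, with probability proportional to $1/\#\operatorname{Aut}\mathcal E$. Choose a trivialization of $\mathcal E$ over $O$ uniformly. Then
$$\Lambda=H^0(\Sigma\setminus x,\mathcal E)\subset V$$
is a random lattice with $\Lambda\cap O^n=H^0(\Sigma,\mathcal E)$ and $\operatorname{Dim}\Lambda=\chi(\mathcal E)$.

**Theorem 1.4.** *Fix $q$, $n\ge3$ and $\alpha$. Take any sequence $(\Sigma_i,x_i,t_i,\mathcal L_i)$ of such data with $\chi(\mathcal E)=\alpha$.*

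a) *The laws of $\Lambda$ converge to $\mu_\alpha$ if and only if the gonality of $\Sigma_i$ over $\mathbb F$ tends to infinity.*

b) *In this case, for each $h\ge\max(0,\alpha)$,*
$$\lim_{i\to\infty}\operatorname{Prob}\{h^0(\mathcal E)=h\}=\frac{q^{-h(h-\alpha)}\prod_{j\ge1}(1-q^{-j})}{\prod_{j=1}^{h}(1-q^{-j})\prod_{j=1}^{h-\alpha}(1-q^{-j})}.\tag{1.1}$$

This gives the limiting mass of every Brill–Noether locus with fixed $h^0$ and $h^1$. For $\alpha=0$, the proportion of bundles outside the generalized theta divisor tends to $\prod_{j\ge1}(1-q^{-j})$. The proof is in Section 7.

**1.4. Earlier work on invariant measures.** The papers [N1], [N2] concern the full symmetry group of $\mu_\alpha$ and its unitary representations. Theorem 1.1 is closer to Ratner's theorem [R], [MT]. In positive characteristic, measures invariant under semisimple groups were studied by Einsiedler and Ghosh [EG] and by Mohammadi and Salehi Golsefidy [MS]. Those results concern finite-dimensional homogeneous spaces. Here finite dimensionality has to be proved.

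The real analog is the problem of invariant point processes, with the Poisson process in the role of $\mu_\alpha$. Rühr, Smilansky and Weiss [RSW] describe the invariant processes that are assumed to be of cut-and-project type. Frączyk and Machado [FM] conjecture a dichotomy between Poisson and cut-and-project behavior for $\mathrm{ASL}_n(\mathbb R)$, and prove a discrete version for subsets of $\mathbb Z^n$. Theorem 1.1 is such a dichotomy for random subspaces of $K^n$.

We borrow several ideas. Extra invariance is obtained from nearby generic points, as in [R], [MT], [EMV]. Lemma 2.1 is modeled on Veech's Siegel measures [V], Lemma 3.2 on the Burchnall–Chaundy theorem [BC], and Proposition 1.2 on Meyer's theorem [M]. Subsection 6.2 uses Boshernitzan's recurrence argument [B].

**1.5. Earlier work on sections.** The map $\mathcal E\mapsto\Lambda$ is the Krichever construction, see [SW]. The law (1.1) is the limiting law of the nullity of a random matrix, familiar from [CL]. For $\alpha=0$ it is the normalized list of orbit measures in [N1, Proposition 1.4].

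For line bundles, Shende and Tsimerman [ST] treat hyperelliptic curves, and Khuri-Makdisi [KM] gives upper bounds on all curves. For module lattices over number fields of growing degree, Gargava, Serban and Viazovska [GSV] obtain Poisson moments by Rogers' formula, which needs the rank to exceed the order of the moment. Corollary 1.3 allows us to use only pairs of sections. I know of no earlier determination of the law of $h^0$ in the regime of Theorem 1.4.

**1.6. Scheme of the proof.** Section 3 reduces the theorem to measures with no extra unipotent symmetries. For such a measure, Section 4 finds finitely many hidden bounded coordinates on $\Lambda$. Section 5 shows that nearby typical lattices differ, to first order, by linear changes of all coordinates and a change of the variable $t$. So the coefficients of linear relations among lattice vectors vary in a set of dimension at most one. In Section 6 recurrence turns this into a collinear pair, which suffices by Section 2.

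**1.7. Notation.** We set $|t|=q^{-1}$, $\partial=d/dt$, $G_0=\mathrm{SL}_n(O)$, $B_r=t^{-r}O^n$, and use maximum norms. The letter $R$ denotes a power of $q$, and $C$ denotes constants. We write $A\ll B$ for $|A|\le CB$.

The pairing $\operatorname{Res}\sum v_i\xi_i\,dt$ makes $V$ self-dual. We have $B_r^\perp=B_{-r}$ and $\operatorname{Dim}\Lambda^\perp=-\operatorname{Dim}\Lambda$. For operators, $T^*$ is the adjoint and $h^\vee=(h^*)^{-1}$. Put
$$\pi_r(\Lambda)=\bigl((\Lambda\cap B_r)+B_{-r}\bigr)/B_{-r},\qquad \mathcal K_r=\{\Lambda:\ \Lambda\cap B_{-r}=0,\ \Lambda+B_r=V\}.$$
The compact open sets $\mathcal K_r$ exhaust $\mathbf{Gr}$. For $\Lambda\in\mathcal K_r\cap\mathbf{Gr}^\alpha$ we have $\#(\Lambda\cap B_r)=q^{nr+\alpha}$. In Sections 5–6, limits of closed subspaces are taken in the compact Chabauty topology. For $V$ it is defined by the maps $\pi_r$, and on each $\mathcal K_r$ it agrees with the topology of $\mathbf{Gr}$.

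We use two standard facts on unitary representations, for $j\ge2$. A vector fixed by an unbounded subgroup of $\mathrm{SL}_j(K)$ is fixed by $\mathrm{SL}_j(K)$ (Howe–Moore [HM]). In a representation of $\mathrm{SL}_j(K)\ltimes(K^j)^m$, a vector fixed by $\mathrm{SL}_j(K)$ is fixed by the whole group (Mautner's lemma). All families below are measurable, and equivariance is understood almost everywhere.

## 2. Invariant random lattices

**2.1. Mean numbers of tuples.** For $m\ge0$, the unimodular group $H=G\ltimes\operatorname{Mat}_{n\times m}(K)$ acts on $V\times O^m$ by $(v,z)\mapsto(gv+\varepsilon z,z)$. Let $1\le s\le n-1$. Call an $(m+s)$-tuple in $V\times O^m$ *regular* if it is independent over $K$ and the $z$-components of its first $m$ vectors form a matrix in $\mathrm{GL}_m(O)$. The *upper density* of a set $\mathcal A$ of such tuples is
$$\limsup_{r\to\infty}\ q^{-nr(m+s)}\,\#\bigl(\mathcal A\cap(B_r\times O^m)^{m+s}\bigr).$$

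**Lemma 2.1.** *Let $\mathcal A$ be a random countable set of regular tuples with $H$-invariant law and upper density at most $\theta$ almost surely. For each compact set $\Phi$ of regular tuples, $\mathbf E\,\#(\mathcal A\cap\Phi)\le C_\Phi\theta$.*

*Proof.* Write the $V$-components of a tuple as $(X_1,X_2)$ and its $z$-components as $(Z_1,Z_2)$, with $m+s$ columns. Put $Y=X_2-X_1Z_1^{-1}Z_2$. The action is $X_1\mapsto gX_1+\varepsilon Z_1$, $Y\mapsto gY$. It suffices to treat the open set $\Phi$ where $X_1,Y$ are integral and the top $s\times s$ minor of $Y$ is a unit, since its translates cover all regular tuples.

Let $g_r=\operatorname{diag}(t^{-r}1_s,1,\dots,1,t^{sr})$. For fixed $Z_1,Z_2$, the set $g_r\Phi$ lies in one orbit of the compact group $G_0\ltimes t^{-r}\operatorname{Mat}_{n\times m}(O)$, and fills a proportion at most $q^{-nr(m+s)}$ of it. Let $D_r$ be the event that the expression under the $\limsup$ is at most $\theta+\eta$. It is invariant under this compact group, so
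$$\mathbf E\bigl[1_{D_r}\,\#(\mathcal A\cap g_r\Phi)\bigr]\le\theta+\eta.$$
The probability of $D_r$ tends to $1$. Apply $g_r^{-1}$ and Fatou's lemma, and let $\eta\to0$. $\square$

Let $\mu$ be a $G$-invariant probability measure on $\mathbf{Gr}^\alpha$. Take $m=0$ and $s=1,2$. Since $G$ is transitive on $K$-independent $s$-tuples, we obtain two facts.

**(S1)** The mean number of independent $s$-tuples of $\Lambda$ in a Borel set $\Phi$ is at most $C(n,q)\,q^{s\alpha}\operatorname{vol}\Phi$.

**(S2)** If an equivariant family of independent $s$-tuples of $\Lambda$ is nonempty with positive probability, then it has positive upper density with positive probability.

**2.2. Palm measures.** Equip the space of lattices with a marked independent $s$-tuple with $\mu$ times counting measure. It fibers equivariantly over the homogeneous space of tuples. By (S1), it is induced from a finite measure $\nu_s$ on the lattices containing a fixed tuple, and $\nu_s$ is invariant under the stabilizer of that tuple.

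Let $P\subset G$ be the stabilizer of the vector $e_1$.

**Lemma 2.2.** *A $P$-equivariant family of probability measures on the compact groups $\operatorname{Hom}(\Lambda,\mathbb F)$ is $G$-equivariant.*

*Proof.* Its Fourier coefficients form a bounded $P$-invariant function of $(\Lambda,v)$, where $v\in\Lambda\setminus0$. The orbit $Pe_n$ is conull in $V$. So this function corresponds to a function on the fiber over $e_n$, invariant under the stabilizer of $e_n$ in $P$. That group contains an unbounded subgroup of $\mathrm{SL}_{n-1}(K)$. By Howe–Moore and Mautner, applied in $L^2(\nu_1)$, the function is invariant under the full stabilizer $\mathrm{SL}_{n-1}(K)\ltimes K^{n-1}$. This means that the original function is $G$-invariant. $\square$

**2.3. Collinear pairs.** Define
$$\Phi_R(C)=\{(v,w):\ |v|\le CR,\ \ |w-fv|\le CR^{1-n}\text{ for some }|f|\le C\}.$$
For fixed $v$, the possible $w$ lie in $\ll R^n$ balls of radius $CR^{1-n}$. Hence
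$$\operatorname{vol}\Phi_R(C)\ll R^{n(3-n)}\le1.\tag{2.1}$$
Put $\Lambda_f=\Lambda\cap f^{-1}\Lambda$. The element $f$ commensurates $\Lambda$ exactly when $[\Lambda:\Lambda_f]<\infty$.

**Proposition 2.3.** *If $\mu$ is ergodic and collinear pairs occur with positive probability, then case* b) *of Theorem 1.1 holds.*

*Proof.* Choose a compact ball $J\subset K\setminus\mathbb F$ and a number $M$ so that the equivariant family
$$\mathcal A=\{v\in\Lambda\setminus0:\ Jv\cap\Lambda\ne\varnothing,\ \#(\Lambda\cap Ov)\le M\}$$
is nonempty with positive probability. For $v\in\mathcal A$ let $f_v$ be the least, in a fixed Borel order, of the finitely many $f\in J$ with $fv\in\Lambda$.

Suppose that almost surely $f_v\ne f_{v'}$ for all independent $v,v'\in\mathcal A$. By (S2), with positive probability there are infinitely many $R$ for which $\mathcal A$ has $\gg R^n$ vectors of norm exactly $R$. The constants may depend on $\Lambda$. A line contains at most $M$ of these vectors, so we can keep $\gg R^n$ pairwise independent ones. By the pigeonhole principle they contain $\gg R^n$ disjoint pairs $v,v'$ with $|f_v-f_{v'}|\ll R^{-n}$.

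The pair $(v+v',f_vv+f_{v'}v')$ lies in $\Phi_R(C)$ and spans the same plane as $v,v'$. A plane contains $\ll R^2$ lattice vectors of norm at most $R$. So $\Phi_R(C)$ contains $\gg R^{n-2}\ge R$ independent pairs of $\Lambda$. But by (S1), (2.1) and Borel–Cantelli, this number is almost surely $o(R)$ for every $C$. This is a contradiction.

Hence, by (S2), pairs with $f_v=f_{v'}$ have positive upper density with positive probability. For such $\Lambda$ there is $M'$ such that, for infinitely many $r$, some $f\in J$ satisfies $[\Lambda\cap B_r:\Lambda_f\cap B_r]\le M'$. For large $r$, each such $\Lambda_f$ has a nonzero vector in a fixed ball containing more than $M'$ vectors of $\Lambda$. This leaves finitely many possible $f$. So the set $\{f\in J:[\Lambda:\Lambda_f]\le M'\}$ is finite and nonempty. It is a $G$-invariant function of $\Lambda$, hence almost surely constant. $\square$

**2.4. Proof of Proposition 1.2.** Put $Z=(f^{-1}\mathbb F[[f^{-1}]])^e$. For the "if" part, $M\cap(V\times f^{-1}Z)$ has finite index in $M\cap(V\times Z)$, and $f$ maps the former into the latter.

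Conversely, extend $f:\Lambda_f\to\Lambda$ to a linear map $\tilde f:\Lambda\to\Lambda$. Then $\tilde fv-fv=\sum_{i=1}^e\chi_i(v)w_i$ for some $w_i\in V$ and some linear $\chi:\Lambda\to\mathbb F^e$. Set
$$y(v)=\sum_{j\ge0}\chi(\tilde f^jv)f^{-j-1},\qquad M=\Bigl\{\bigl(v-\sum a_iw_i,\ a+y(v)\bigr):v\in\Lambda,\ a\in\mathbb F[f]^e\Bigr\}.$$
Since $fy(v)=\chi(v)+y(\tilde fv)$, we have $fM\subset M$. The intersection of $M$ with $V\times Z$ is the graph of $y$, and $M$ surjects onto the quotient by $V\times Z$. So $M$ is discrete and cocompact. $\square$

## 3. The ring of a measure

**3.1. Elementary operators.** Let $\operatorname{End}K$ be the ring of continuous $\mathbb F$-linear operators in $K$, with uniform convergence on compact sets. For $i\ne j$ and $S\in\operatorname{End}K$ put $e_{ij}(S)v=v+S(v_j)e_i$. For a $G$-invariant probability measure $\mu$ on $\mathbf{Gr}^\alpha$ define
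$$\mathcal R=\{S:\ e_{ij}(S)\text{ preserves }\mu\}.$$
Conjugation by signed permutations shows that $\mathcal R$ does not depend on $i,j$. It is closed and contains $K$. It is a ring, because $[e_{12}(S),e_{23}(S')]=e_{13}(SS')$.

**Lemma 3.1.** *If $\mathcal R=\operatorname{End}K$, then $\mu=\mu_\alpha$. Also, $\mu_\alpha\{\dim(\Lambda\cap O^n)=h\}$ is the right-hand side of (1.1).*

*Proof.* Take for $S$ the matrix units on the monomials $t^{-r},\dots,t^{r-1}$. The operators $e_{ij}(S)$ generate $\mathrm{SL}(B_r/B_{-r})$. So $\pi_r(\Lambda)$ is uniform given its dimension, and this dimension is $nr+\alpha$ with probability tending to $1$. The same holds for $\mu_\alpha$. Thus the total variation distance between the $\pi_r$-images of the two measures tends to $0$, and $\mu=\mu_\alpha$.

With $N=nr$, the required probability is therefore the limit of
$$q^{(N-h)(N+\alpha-h)}\binom Nh_q\binom N{h-\alpha}_q\Big/\binom{2N}{N+\alpha}_q,$$
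which is (1.1). $\square$

**3.2. Closed rings containing $K$.**

**Lemma 3.2.** *If $\mathcal R\ne\operatorname{End}K$, then $\mathcal R=\operatorname{End}_{K'}K$ for a closed subfield $K'\supset\mathbb F$ of finite index.*

*Proof.* Let $\mathcal N=\{S:SO\subset O\}$. The subspaces $t^r\mathcal Nt^r$ form a base of neighborhoods of zero. As $\mathcal R$ is a closed proper $K$-bimodule, $\mathcal R+\mathcal N\neq\operatorname{End}K$.

The class of $S$ modulo $\mathcal N$ is given by the finitely supported matrix $\operatorname{Res}t^iS(t^j)\,dt$, $i,j\ge0$. So some nonzero series $\phi=\sum\phi_{ij}x^iy^j$ gives a functional $\sum\phi_{ij}\operatorname{Res}t^iS(t^j)\,dt$ vanishing on $\mathcal R$. Applying it to all $t^aSt^b$, we get $\sum\phi_{ij}t^iSt^j=0$ for $S\in\mathcal R$.

Thus $\phi$ annihilates $\mathcal R$ as an $\mathbb F[[x,y]]$-module, where $x$ and $y$ act invertibly. By the Weierstrass preparation theorem we can replace $\phi$ by a monic polynomial in $y$ with nonzero constant term. Then all sequences $(S(t^j))_{j\in\mathbb Z}$ satisfy one linear recurrence over $K$. So $\mathcal R$ has finite left dimension over $K$.

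The Jacobson–Bourbaki theorem [J] states that a ring of additive endomorphisms of a field $K$, containing $K$ and of finite dimension over it, equals $\operatorname{End}_{K'}K$, where its commutant $K'$ is a subfield of finite index. Here $K'$ is closed and contains $\mathbb F$. $\square$

In this situation $K'=\mathbb F((t'))$, and the $e_{ij}(S)$ with $S\in\mathcal R$ generate $\mathrm{SL}_{n[K:K']}(K')\supset G$. The ring $\mathcal R'$ of $\mu$ relative to this group satisfies $\operatorname{Mat}_{[K:K']}(\mathcal R')\subset\mathcal R$, so $\mathcal R'=K'$. We may therefore replace $K$ by $K'$. By Lemma 3.1 and Proposition 2.3, Theorem 1.1 reduces to the following statement.

**Theorem 3.3.** *If $\mu$ is ergodic and $\mathcal R=K$, then collinear pairs occur with positive probability.*

In Sections 4–6 we assume these hypotheses. They also hold for the law $\mu^\perp$ of $\Lambda^\perp$.

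## 4. Hidden coordinates

**4.1. Framed lattices.** By (S1), almost surely $\Lambda\cap Ke_1=0$. For such $\Lambda$ and a bounded $\mathbb F$-linear map $\psi:\Lambda\to K$ put
$$\Lambda^\psi=\{v+\psi(v)e_1:v\in\Lambda\}.$$
We identify $\Lambda^\psi$ with $\Lambda$ by projection along $e_1$. Among lattices meeting $Ke_1$ trivially, the fiber of the map $\Lambda\mapsto\Lambda+t^jOe_1$ through $\Lambda$ consists of the $\Lambda^{t^j\psi}$ with $\psi\in\operatorname{Hom}(\Lambda,O)$.

**Proposition 4.1.** *There are $m\ge0$, a conull set $\mathcal X$ of such lattices, and free $O$-submodules $\Psi_\Lambda\subset\operatorname{Hom}(\Lambda,O)$ of rank $m$, for $\Lambda\in\mathcal X$, with the following properties.*

a) *A basis $z=(z_1,\dots,z_m)$ of $\Psi_\Lambda$ stays independent modulo $t$.*

b) *If $\Lambda,\Lambda'\in\mathcal X$ and $\Lambda+Oe_1=\Lambda'+Oe_1$, then $\Lambda'=\Lambda^\psi$ with $\psi\in\Psi_\Lambda$.*

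c) *Call the graph $L\subset V\times O^m$ of such a basis a framed lattice. There is an $H$-invariant, $G$-ergodic probability measure $\tilde\mu$, carried by framed lattices, which projects to $\mu$.*

By a), some $m$ vectors of $\Lambda$ have $z$-values forming a matrix in $\mathrm{GL}_m(O)$.

**4.2. The first digit.** Disintegrate $\mu$ along the above fibers. Let $\rho^j_\Lambda$ be the resulting law of $\psi\in\operatorname{Hom}(\Lambda,O)$. These laws satisfy two rules.

(i) If $g\in G$ and $ge_1=t^lue_1$ with $u\in O^\times$, then $\rho^{j+l}_{g\Lambda}$ is the image of $\rho^j_\Lambda$ under $\psi\mapsto u\,\psi\circ g^{-1}$.

(ii) If $\Lambda$ has law $\mu$ and $\psi$ has law $\rho^0_\Lambda$, then $\Lambda^\psi$ has law $\mu$. For $s\ge0$, the measure $\rho^{-s}_{\Lambda^\psi}$ is the translate of $\rho^{-s}_\Lambda$ by $-t^s\psi$.

Let $\bar\rho^j_\Lambda$ be the reduction of $\rho^j_\Lambda$ modulo $t$. By (i) it is $P$-equivariant, so it is $G$-equivariant by Lemma 2.2. Then (i) shows that it does not depend on $j$ and is $\mathbb F^\times$-invariant. Comparing (ii) for $s=0$ and $s=1$, we see that $\bar\rho_\Lambda$ is invariant under translation by almost all of its own points. So it is the Haar measure of a closed subspace $A_\Lambda\subset\operatorname{Hom}(\Lambda,\mathbb F)$.

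Consequently, given the first $j$ digits of $\psi$, the next digit is uniform on a coset of $A_{\Lambda^\psi}$.

The dimension $m$ of $A_\Lambda$ is constant by ergodicity. Suppose it is infinite. The annihilator of $A_\Lambda$ in $\Lambda$ then has density zero, and it vanishes by (S2). So all digits are uniform on $\operatorname{Hom}(\Lambda,\mathbb F)$, and $\rho^0_\Lambda$ is Haar measure on $\operatorname{Hom}(\Lambda,O)$. An operator $e_{1n}(S)$ with $SK\subset O$ acts on each fiber by a translation, so it preserves $\mu$. This contradicts $\mathcal R=K$. Thus $m<\infty$.

**4.3. End of the proof of Proposition 4.1.** Modulo $t^s$, the measure $\rho^0_\Lambda$ is uniform on a set of $q^{ms}$ maps. Their digits span a finite $P$-equivariant subspace $D_\Lambda\subset\operatorname{Hom}(\Lambda,\mathbb F)$. It is $G$-equivariant, by Lemma 2.2 applied to its Haar measure.

Pairs consisting of $\Lambda$ and a subset of $(D_\Lambda)^s$ form a finite extension of the probability $G$-space $(\mathbf{Gr},\mu)$. Our set of maps is a $P$-invariant section of this extension. By Howe–Moore it is $G$-invariant. So $\rho^0_\Lambda$ is $G$-equivariant. By (i), all $\rho^j_\Lambda$ equal one $O^\times$-invariant measure $\rho_\Lambda$.

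Now (ii) says that the translates of $\rho_\Lambda$ by $-\psi$ and by $-t^s\psi$ both equal $\rho_{\Lambda^\psi}$. Letting $s\to\infty$, we find that $\rho_\Lambda$ is the Haar measure of a closed subgroup $\Psi_\Lambda$, and that $\Psi_{\Lambda^\psi}=\Psi_\Lambda$. This subgroup is stable under $O^\times$, hence under $O$. Lifts of a basis of $A_\Lambda$ generate a free submodule having $q^{ms}$ elements modulo $t^s$ for every $s$, so they form a basis of $\Psi_\Lambda$. This gives a). For b), keep only the lattices lying in the support of their own conditional measure.

Choose a basis $z$ of $\Psi_\Lambda$ uniformly. The law of its graph is $G$-invariant. It is also invariant under $(v,z)\mapsto(v+\lambda(z)e_1,z)$ for every $O$-linear $\lambda:O^m\to O$, because this is a translation of each fiber. These maps and $G$ generate $H$. By Mautner's lemma, almost every $G$-ergodic component of this law is $H$-invariant. A typical component satisfies c). $\square$

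We write $m^*$ and $z^*$ for the corresponding objects of $\mu^\perp$.

## 5. Nearby lattices

**5.1. Generic lattices.** Put $a=\operatorname{diag}(t^{-1},1,\dots,1,t)$, and let $k$ be uniformly distributed in $G_0$.

Let $N_j$, $j\ge1$, be the compact group of operators $g\sigma$, where $g\in\mathrm{GL}_n(O)$, $g\equiv1\bmod t^j$, and $\sigma$ is a substitution with $\sigma(t)\equiv t\bmod t^{j+1}$. For $h\in N_j$ we have $|hv-v|\le q^{-j}|v|$. Invariance of residues gives $\sigma^\vee=\partial(\sigma(t))\cdot\sigma$, so $N_j^\vee=N_j$. On $V\times O^m$ these groups act through the first factor.

**Lemma 5.1.** *There is a compact set $\tilde E$ of framed lattices, lying over some $\mathcal K_{r_0}$, with $\tilde\mu(\tilde E)>3/4$ and the following property. If $L_i\in\tilde E$, $h_i\to1$ in $N_1$ and $r_i\to\infty$, then the law of $(k,a^{r_i}kh_iL_i)$ tends to $dk\times\tilde\mu$.*

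*Proof.* We recall a standard decay estimate, cf. [HT]. Let $F,F'\in L^2(\tilde\mu)$ have mean zero and be fixed by the congruence subgroup $G_s$ of level $t^s$. The group $e_{12}(K)e_{n2}(K)\simeq K^2$ has no fixed vectors of mean zero. So the spectral measures of $F,F'$ live on $K^2\setminus0$. They are invariant under a congruence subgroup of $\mathrm{SL}_2(O)$. Hence they give mass $\ll q^{-r}$ to the cones $|\xi_1|\le q^{-r}|\xi_2|$ and $|\xi_2|\le q^{-r}|\xi_1|$. As $a^r$ maps the complement of one cone into the other, $\langle a^rF,F'\rangle\ll q^{-r/2}$. The Cartan decomposition gives $\langle e_{1n}(x)F,F\rangle\ll(1+|x|)^{-1/2}$.

By the triangular decomposition of $G_s$, the mean of $F(a^rkL)$ over $k\in G_s$ equals $(\Pi_rF)(a^rL)$. Here $\Pi_r$ is averaging over a compact group containing $e_{1n}(t^{s-2r}O)$. Thus $\sum_r\|\Pi_rF\|^2<\infty$, and these means tend to $0$ almost surely. Use countably many locally constant $F$ and all cosets of the groups $G_s$ in $G_0$. Egorov's theorem then gives $\tilde E$ with the required property for $h_i=1$.

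For $h=g\sigma\in N_j$ put $D=\operatorname{diag}(\det g,1,\dots,1)$ and $k'=\sigma^{-1}(D^{-1}kg)$, with $\sigma^{-1}$ applied to the entries. Then $a^rkh=h'a^rk'$ with $h'\in N_j$. The map $k\mapsto k'$ preserves $dk$ and is uniformly close to the identity for large $j$. This gives the general case. $\square$

Choose such a set also for $\mu^\perp$. Let $E$ consist of the $\Lambda$ for which both $\Lambda$ and $\Lambda^\perp$ have frames in the respective sets. It is compact, and $\mu(E)>1/2$. We always choose frames in these sets. Along convergent sequences we pass to subsequences on which the frames converge.

**5.2. Detecting a functional on short vectors.**

**Lemma 5.2.** *Let $\Lambda\in\mathcal K_{r_0}$, and let $g\in G$ be diagonal with $|g^{-1}|=q^\rho$. Let $\chi:\Lambda\to\mathbb F$ be linear and nonzero on $\Lambda\cap B_\rho$. For $j\ge0$, the probability that $\chi$ vanishes on $\Lambda\cap(gk)^{-1}B_j$ is at most $C(n,q,r_0)\,q^{-j}$.*

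*Proof.* The functional $\chi$ is a coset of $\Lambda^\perp$ which avoids $B_{-\rho}$. The event says that this coset meets $k^*gB_{-j}$. The coset has a bounded number of points in each unit ball, and $G_0$ is transitive on spheres. So its points outside $B_0$ contribute $\ll\operatorname{vol}(gB_{-j})=q^{-nj}$. Each point in $B_0$ has norm greater than $q^{-\rho}$, while one side of the box $gB_{-j}$ has length $q^{-\rho-j}$. Such a point contributes $\ll q^{-j}$. $\square$

**5.3. Displacement far inside the window.** In this subsection and the next, let $\Lambda_i,\Lambda_i'\in E$ tend to $\Lambda$, let $h_i\to1$ in $N_1$, and suppose
$$\pi_{r_i}(h_i\Lambda_i)=\pi_{r_i}(\Lambda_i'),\qquad r_i\to\infty.$$
Fix a compact open complement $W$ of $\Lambda$. For large $i$ there is a unique $T_i:V\to W$ vanishing on $W$ with $\Lambda_i'=(1+T_i)h_i\Lambda_i$. Equality of the windows means $T_iB_{r_i}\subset B_{-r_i}$. The dual lattices are in the same situation, with the operators $h_i^\vee$ and $-T_i^*$.

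Transport the frame $z_i$ of $\Lambda_i$ to $h_i\Lambda_i$. Let $z$ be the limiting frame of $\Lambda$.

**Lemma 5.3.** *Let $l_i\to\infty$, $l_i\le r_i/2$. There is $\varepsilon\in\operatorname{Mat}_{n\times m}(O)$ such that, along a subsequence,*
$$t^{-r_i}T_iv-\varepsilon z_i(v)\to0\quad\text{uniformly in }v\in h_i\Lambda_i\cap B_{r_i-l_i}.$$

*Proof.* Put $g_i=\operatorname{diag}(1,t,1,\dots,1,t^{-1})^{l_i}a^{r_i}$. Decreasing $l_i$ only strengthens the assertion. So, by a diagonal argument, we may assume that the convergence of Lemma 5.1 holds for both our sequences with $g_i$ in place of $a^{r_i}$. We have $|g_i^{-1}|=q^{r_i-l_i}$, and $t^{r_i}g_i$ tends to the matrix unit $E_{11}$.

Write $y_i(v)=t^{-r_i}T_iv$. Consider the subspaces
$$Z_i=\{(z_i(v),y_i(v)):v\in h_i\Lambda_i\cap B_{r_i-l_i}\}\subset O^m\times O^n,$$
$$M_i(k)=\{(g_ikv,z_i(v),y_i(v)):v\in h_i\Lambda_i\cap B_{r_i}\}\subset V\times O^m\times O^n.$$
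Along a subsequence $Z_i\to Z$, and $(k,M_i(k),g_ik\Lambda_i')$ converges in law to some $(k,M,\Lambda'')$.

Since $(g_ik)^{-1}B_{l_i}\subset B_{r_i}$, the restriction to $B_{r_i}$ disappears in the limit. So the projection of $M$ to $V\times O^m$ has law $\tilde\mu$. The lattice $\Lambda''$ has law $\mu$. The identity $g_ik(v+T_iv)=g_ikv+t^{r_i}g_ik\,y_i(v)$ gives
$$\Lambda''=\{v+\ell_k(y)e_1:(v,z,y)\in M\},$$
where $\ell_k$ is the first row of $k$. By Proposition 4.1.b, almost surely there is an $O$-linear form $\lambda$ with $\ell_k(y)=\lambda(z)$ on $M$.

Fix $s$. Take the finitely many $\mathbb F$-linear functionals on $(O/t^s)^{m+n}$ that are nonzero on $Z_i$. Compose them with $(z_i,y_i)$, extend them to $h_i\Lambda_i$, and apply Lemma 5.2. With probability at least $1-C_sq^{-j}$, the vectors of $M_i(k)$ lying over $B_j$ project onto a space containing $Z_i$ modulo $t^s$. Let $i$, then $j$, then $s$ tend to infinity. Almost surely the closure of the projection of $M$ to $O^m\times O^n$ contains $Z$.

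Thus for almost every $k$ the function $\ell_k(y)$ on $Z$ is an $O$-linear form in $z$. Choose $n$ such rows $\ell_k$ forming a basis of $O^n$. We get $y=\varepsilon z$ on $Z$, which is the assertion. $\square$

**5.4. Displacement at the edge of the window.** We write tuples of vectors as matrices.

**Lemma 5.4.** *Let tuples $X_i$ of $h_i\Lambda_i$ tend to $X$, and let tuples $\Xi_i$ of $(h_i\Lambda_i)^\perp$ tend to $\Xi$. Assume that $z(X)$ and $z^*(\Xi)$ have ranks $m$ and $m^*$, and that*
$$t^{-r_i}T_iX_i\to0,\qquad t^{-r_i}T_i^*\Xi_i\to0.$$
*Then for infinitely many $i$ there is $h'\in N_{r_i}$ with $\pi_{r_i+1}(h'h_i\Lambda_i)=\pi_{r_i+1}(\Lambda_i')$.*

*Proof.* Put $S_i=t^{-r_i}T_it^{-r_i}$, so that $S_iB_0\subset B_0$. Any matrix $\varepsilon$ given by Lemma 5.3, along any subsequence, satisfies $\varepsilon z(X)=0$ and so vanishes. Hence for every $s$ there is $l$ with $S_iB_{-l}\subset B_{-s}$ for all large $i$. Indeed, otherwise some sequence $l_i\to\infty$ would violate that lemma. The same argument for $S_i^*$ gives $S_iB_s\subset B_l$. So a subsequence of $S_i$ converges uniformly on compact sets to a continuous operator $S$ with $SB_0\subset B_0$.

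Since $t^ra^r\to E_{11}$ and $t^ra^{-r}\to E_{nn}$, we have
$$a^{r_i}k(1\pm T_i)k^{-1}a^{-r_i}\longrightarrow e_{1n}(\pm\ell Su),$$
uniformly in $k$ and on compact sets. Here $\ell$ is the first row of $k$, and $u$ is the last column of $k^{-1}$. Apply Lemma 5.1 to both sequences of lattices. It follows that $e_{1n}(\ell Su)$ preserves $\mu$ for almost all $k$, and then for all $k$ by continuity. As $\mathcal R=K$, we obtain
$$\ell Su\in K\quad\text{whenever }|\ell|=|u|=1,\ \ell u=0.$$

For $D=St-tS$ this gives $\ell Du=0$. Coordinate rows and columns show that $D$ is diagonal. The row $e_i+fe_j$ and the column $fe_i-e_j$ give $D_{ii}f=fD_{jj}$ for $f\in O$. So $D$ is multiplication by some $\delta\in O$. Then $S-\delta\partial$ commutes with $t$, and
$$S=A+\delta\partial,\qquad A\in\operatorname{Mat}_n(O).$$

With $r=r_i$, set $\sigma(t)=t+\delta t^{2r}$ and $h'=(1+t^{2r}A+r\delta t^{2r-1})\sigma$. Then
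$$|h'v-v-t^rSt^rv|\le q^{2-4r}|v|.$$
For large $i$, therefore, $h'$ and $1+T_i$ agree on $B_{r+1}$ modulo $B_{-r-1}$. Both preserve $B_{r+1}$, so the windows agree. $\square$

**5.5. Tangent directions.** For $\Lambda\in E$ and a tuple $X$ of its vectors, put
$$\mathcal T(\Lambda,X)=\{AX+\delta\,\partial X+\varepsilon z(X):\ A\in\operatorname{Mat}_n(K),\ \delta\in K,\ \varepsilon\in\operatorname{Mat}_{n\times m}(K)\}.$$
Call $X$ *nondegenerate* if the linear map from $(A,\delta,\varepsilon)$ onto this space is injective. These notions do not depend on the frame.

For $\zeta\in\operatorname{Mat}_{n\times m^*}(O)$ let $\Lambda[\zeta]=\{\xi+\zeta z^*(\xi):\xi\in\Lambda^\perp\}^\perp$. If $\zeta\equiv0\bmod t^j$, then $\Lambda[\zeta]\cap B_j=\Lambda\cap B_j$. By Proposition 4.1.c for $\mu^\perp$ and martingale convergence, there are $j_0$ and a set $E'\subset E$ of positive measure with the following property. For $\Lambda\in E'$ and $j\ge j_0$, more than half of the $\zeta\equiv0\bmod t^j$ satisfy $\Lambda[\zeta]\in E$.

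**Proposition 5.5.** *Let $\Lambda_i,\Lambda_i'\in E'$ tend to $\Lambda$. Let their tuples $X_i,X_i'$ tend to a nondegenerate tuple $X$, and let $g_i\to1$ in $\mathrm{GL}_n(O)$. Then*
$$\operatorname{dist}\bigl(X_i'-g_iX_i,\ \mathcal T(\Lambda,X)\bigr)=o\bigl(|X_i'-g_iX_i|\bigr).$$

*Proof.* We may pass to subsequences. Choose an $m^*$-tuple $\Xi$ in $\Lambda^\perp$ with $z^*(\Xi)\in\mathrm{GL}_{m^*}(O)$. Choose tuples $\Xi_i,\Xi_i'\to\Xi$ in the dual lattices, and let $j_i\to\infty$ slowly.

As $\zeta\equiv0\bmod t^{j_i}$ varies, $\Xi_i+\zeta z_i^*(\Xi_i)$ runs uniformly over the ball of radius $q^{-j_i}$ about $\Xi$. The same holds for $\Xi_i'$, and $g_i^\vee$ preserves this ball. By the definition of $E'$, we can replace the two lattices by suitable $\Lambda_i[\zeta],\Lambda_i'[\zeta']\in E$ so that
$$\Xi_i'=g_i^\vee\Xi_i.\tag{5.1}$$
The new lattices still tend to $\Lambda$ and still contain $X_i,X_i'$.

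As $j_i$ grows slowly, $\pi_{j_i}(\Lambda_i)=\pi_{j_i}(\Lambda_i')$. Choose $h_i\in N_{j_i}$ maximizing the $r_i\le\infty$ for which $\pi_{r_i}(h_i\Lambda_i)=\pi_{r_i}(\Lambda_i')$. Write
$$h_i=(1+A_i)\sigma_ig_i,\qquad\sigma_i(t)=t+\delta_i,\qquad\eta_i=\max(|A_i|,|\delta_i|).$$
Then
$$h_iX_i-g_iX_i=A_iX+\delta_i\partial X+o(\eta_i),\qquad|h_i^\vee\Xi_i-g_i^\vee\Xi_i|\ll\eta_i.\tag{5.2}$$
If $r_i=\infty$, then $X_i'=h_iX_i$ by discreteness, and (5.2) with nondegeneracy finishes the proof.

Otherwise $X_i'=(1+T_i)h_iX_i$ for large $i$, and similarly for the duals. Lemma 5.3 gives matrices $\varepsilon,\varepsilon^*$ with
$$X_i'-h_iX_i=t^{r_i}\bigl(\varepsilon z(X)+o(1)\bigr),\qquad\Xi_i'-h_i^\vee\Xi_i=t^{r_i}\bigl(\varepsilon^*z^*(\Xi)+o(1)\bigr).$$
By Lemma 5.4 and the maximality of $r_i$, they are not both zero. If $\varepsilon=0$, then $\varepsilon^*\ne0$, and (5.1), (5.2) give $q^{-r_i}\ll\eta_i$. In any case
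$$X_i'-g_iX_i=A_iX+\delta_i\partial X+t^{r_i}\varepsilon z(X)+o(\eta_i+q^{-r_i}).$$
By nondegeneracy the main term has norm $\gg\eta_i+q^{-r_i}|\varepsilon|\gg\eta_i+q^{-r_i}$. $\square$

## 6. Linear relations and recurrence

**6.1. The coefficients lie on a curve.** Let $d=n+m$, and let $L\subset K^d$ be a framed lattice. It spans $K^d$. Indeed, a linear form vanishing on $L$ is bounded on $\Lambda$, so it depends only on $z$, and then it is zero.

Choose a basis $b_1,\dots,b_d\in L$ such that $(b_1,\dots,b_{d-1})$ is regular. Let $c(w)\in K^d$ be the coordinate column of $w$. The form $c_d$ is nonzero on $V$, hence unbounded on $L$. So there are $w_1,w_2\in L$ such that $1,c_d(w_1),c_d(w_2)$ are independent over $\mathbb F$.

There is also $w_3\in L$ with $\partial c(w_3)\ne0$. Otherwise $\partial$ would agree on $L$ with a $K$-linear map. Then $\partial-A$ would be bounded on $\Lambda$, hence on $V$, for some $A\in\operatorname{Mat}_n(K)$. This is impossible, because its commutator with $t$ is the identity.

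Call $(L;b_1,\dots,b_d,w_1,w_2,w_3)$ a *marked lattice*. Marked lattices carry the measure $\tilde\mu$ times counting measure. The matrix of marks is $Mc$, where $M=(b_1,\dots,b_d)$ and $c=(1_d\mid c(w_1),c(w_2),c(w_3))$.

**Proposition 6.1.** *There is a compact set $\Theta$ of marked lattices, of positive measure, such that $c(\Theta)$ can be covered by $\ll\delta^{-1}$ balls of radius $\delta$, for all $0<\delta<1$.*

*Proof.* Write $\varepsilon L$ for the image of $L$ under $(v,z)\mapsto(v+\varepsilon z,z)$. By $H$-invariance and martingale convergence, we can choose $j_1\ge1$ and a compact set $\Theta$ of positive measure whose lattices have two properties. First, $\varepsilon L$ is framed for almost all $\varepsilon$. Second, $\varepsilon L$ lies over $E'$ for more than $2/3$ of the $\varepsilon$ in $\mathcal B=t^{j_1}\operatorname{Mat}_{n\times m}(O)$.

Let $(L_i,M_ic_i)$ and $(L_i',M_i'c_i')$ in $\Theta$ tend to $(L,Mc)$, with $c_i\ne c_i'$. Rescale $c_i'-c_i$ to norm one, and suppose that it converges to $\Delta$. We claim that
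$$\Delta\in K\,\partial c.\tag{6.1}$$

Write $Q=M_iM_i'^{-1}$ in blocks of sizes $n,m$. For $\varepsilon\in\mathcal B$ put
$$g_i=(Q_{11}+\varepsilon Q_{21})^{-1},\qquad\varepsilon_i'=g_i(Q_{12}+\varepsilon Q_{22}),$$
so that $g_i(1\mid\varepsilon)M_i=(1\mid\varepsilon_i')M_i'$. As $Q\to1$, the map $\varepsilon\mapsto\varepsilon_i'$ is an isometry of $\mathcal B$ for large $i$, and so preserves measure. Thus both $\varepsilon L_i$ and $\varepsilon_i'L_i'$ lie over $E'$ for at least a third of the $\varepsilon$. For a set of $\varepsilon$ of positive measure this happens for infinitely many $i$.

Fix such an $\varepsilon$ and put $Y=(1\mid\varepsilon)M$. The $V$-components $X_i,X_i'$ of the moved marks tend to $X=Yc$, and
$$X_i'-g_iX_i=(1\mid\varepsilon_i')M_i'(c_i'-c_i).$$
For almost all $\varepsilon$ the lattice $\varepsilon L$ is framed and $Y\partial c\ne0$. The first $d$ columns of $\partial c$ vanish, so $X$ is then nondegenerate, with
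$$\mathcal T=\{Y'c+\delta Y\partial c:\ Y'\in\operatorname{Mat}_{n\times d}(K),\ \delta\in K\}.$$
Proposition 5.5 gives $Y\Delta\in\mathcal T$. The first $d$ columns of $\Delta$ vanish too, so $Y\Delta$ and $Y\partial c$ are proportional.

Proportionality is an algebraic condition, and it is preserved by left multiplication of $Y$ by $\mathrm{GL}_n(K)$. So it holds for all $Y\in\operatorname{Mat}_{n\times d}(K)$. Fix a first row $y_1$ with $y_1\partial c\ne0$, which determines the ratio, and vary the second row. This gives (6.1).

Take a point in the support of the measure on $\Theta$, and an entry $c_*$ of $c$ with $\partial c_*\ne0$ at that point. By (6.1), we have $|c-c'|\le C|c_*-c_*'|$ for all pairs in some neighborhood of the point. Shrink $\Theta$ to this neighborhood. $\square$

Let $\Gamma\subset K^2$ be the image of $\Theta$ under $(c_d(w_1),c_d(w_2))$. It is compact and has finite one-dimensional Hausdorff measure. For $(f,f')\in\Gamma$, the elements $1,f,f'$ are independent over $\mathbb F$.

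**6.2. Almost collinear triples.**

**Proposition 6.2.** *There are $C$ and $p_0>0$ such that for every large $R$, with probability at least $p_0$, the lattice $\Lambda$ contains $v,w,w'$ with*
$$1\le|v|\le CR,\qquad|w-fv|,\ |w'-f'v|\le CR^{1-n}\quad\text{for some }(f,f')\in\Gamma.\tag{6.2}$$

*Proof.* Consider the $H$-space of pairs $x=(L,b_x)$, where $b_x$ is a regular $(d-1)$-tuple in $L$. For a regular tuple $b$, choose measurably a form $\lambda_b$ of norm one vanishing on $b$, and an $O$-basis $u_1,\dots,u_{n-1}$ of $O^n\cap\ker\lambda_b$. The stabilizer of $b$ in $H$ is the abelian group of maps
$$\varphi_\tau(b):y\mapsto y+\lambda_b(y)\sum\tau_iu_i,\qquad\tau\in K^{n-1}.$$

The action $\tau x=\varphi_\tau(b_x)x$ preserves the measure. Indeed, $h\mapsto\varphi_\tau(hb)h$ is a translation on each coset of the stabilizer, so it preserves Haar measure on $H$. For a probability density $\omega$ on $H$ and $F\ge0$ we therefore have
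$$\int F(\tau x)\,dx=\iint\omega(h)F\bigl(\varphi_\tau(hb_y)hy\bigr)\,dh\,dy=\iint\omega\bigl(\varphi_\tau(hb_y)^{-1}h\bigr)F(hy)\,dh\,dy=\int F(x)\,dx.$$

Let $\Theta'$ be the projection of $\Theta$ to this space, and fix a Borel section $\Theta'\to\Theta$. Let $\Omega\supset\Theta'$ be the set of all $x$ with $b_x$ in a suitable compact set of regular tuples. It is invariant under the $\tau$, and it has finite measure by Lemma 2.1.

Fix a large $C_0$. Call $x\in\Theta'$ *returning* if for some $\tau$
$$C_0<|\tau|\le R,\qquad\tau x\in\Theta',\qquad|c(\tau x)-c(x)|\le C_1R^{1-n}.$$
Cover $c(\Theta)$ by $\ll R^{n-1}/C_1$ balls of radius $C_1R^{1-n}$. Take any $x\in\Omega$ and one of these balls. Those $|\tau|\le R$ for which $\tau x\in\Theta'$ is not returning and $c(\tau x)$ lies in this ball form a set of diameter at most $C_0$. Averaging over $\tau$, we see that the non-returning points have measure $\ll C_0^{n-1}/C_1$. For large $C_1$, therefore, half of $\Theta'$ is returning, for every large $R$.

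Let $x$ be returning. Pull the marks of $\tau x$ back to $L$ by $\varphi_\tau(b_x)^{-1}$. We get $b_1,\dots,b_{d-1},b_d',w_1',w_2',w_3'$ with coefficient matrix $c'=c(\tau x)$. On $\Theta$ the marks are bounded, and $|\lambda_b(b_d)|$ is bounded below. So the $V$-component $v$ of $b_d'-b_d$ has norm comparable to $|\tau|$. For $j=1,2$,
$$w_j'-w_j-c'_{d,d+j}(b_d'-b_d)=\sum_{i\le d}(c'_{i,d+j}-c_{i,d+j})\,b_i\ll R^{1-n}.$$
Taking $V$-components gives (6.2). Finally, the measure on $\Omega$ projects to a finite measure absolutely continuous with respect to $\mu$. So the probability of (6.2) is bounded below. $\square$

**6.3. Proof of Theorem 3.3 for $n\ge4$.** Suppose that there are almost surely no collinear pairs. The first coordinates of points of $\Gamma$ stay away from $\mathbb F$. So for large $R$ the vectors $v,w$ in (6.2) are independent over $K$. After enlarging $C$, the pair lies in $\Phi_R(C)$. By (S1) and (2.1), this has probability $\ll R^{n(3-n)}$. For $n\ge4$ this contradicts Proposition 6.2. $\square$

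**6.4. Proof of Theorem 3.3 for $n=3$.** Keep the same assumption. Now $\Phi_R(C)$ only has bounded volume, and we use the third vector.

Let $\nu_2$ be the Palm measure at $(e_1,e_2)$. For an independent pair $(v,w)$ choose $g_{v,w}\in G$ sending $(e_1,e_2)$ to it. Let $Y(v,w)$ be the set of $g_{v,w}^{-1}w'$, where $w'\in V$ satisfies (6.2).

The pairs in $\Phi_R(C)$ with $|v\wedge w|<\eta/R$ have volume $\ll\sum_{S\le CR}S^3\cdot R\,(\eta/RS)^2\ll\eta^2$, where $S=|v|$ runs over powers of $q$. Fix a small $\eta$, and let $\Phi'_R$ be the rest of $\Phi_R(C)$. Then
$$\int_{\Phi_R'}\nu_2\{\Lambda\cap Y(v,w)\ne\varnothing\}\,dv\,dw\ge p_0/2.\tag{6.3}$$

On $\Phi_R'$ we have $|v|\asymp R$ and $\operatorname{dist}(w,Kv)\asymp R^{-2}$. The vectors $w'$ lie in an $O$-module defined by $|w'|\ll R$ and $\operatorname{dist}(w',Kv)\ll R^{-2}$. This module meets the plane of $v,w$ in bounded combinations of $v,w$, and $\det(v,w,w')\ll R^{-3}$ on it. So the third coordinate $x_3$ is $\ll R^{-3}$ on $Y(v,w)$. Each slice $x_3=\mathrm{const}$ has area at most a constant $C_2$, and the slice $x_3=0$ lies in a fixed ball.

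*Points with $x_3\ne0$.* For $j\ge0$ put
$$\kappa_j(\Lambda)=\lim_{r\to\infty}q^{-2r}\#\{x\in\Lambda\cap B_r:|x_3|=q^{-j}\}.$$
The limit exists, because the analogous ratio for $|x_3|\le q^{-j}$ is nonincreasing in $r$. Also $\sum_j\kappa_j\le\#(\Lambda\cap B_0)<\infty$.

The measure $\nu_2$ is invariant under the shears $x\mapsto x+x_3(\tau_1e_1+\tau_2e_2)$. Average over a growing ball of shears. The mean number of points of the sheared lattice in $Y(v,w)$ with $|x_3|=q^{-j}$ has upper limit at most $C_2\kappa_j(\Lambda)$. Apply this to finitely many $j$, use the reverse Fatou lemma for the indicator of the event, and then let the number of $j$ grow. We get
$$\nu_2\{\Lambda\text{ meets }Y(v,w)\text{ outside }x_3=0\}\le\int\min\Bigl(1,\ C_2\sum_{q^{-j}\le C'R^{-3}}\kappa_j\Bigr)\,d\nu_2.$$
This tends to zero, uniformly in $(v,w)\in\Phi_R'$.

*Points with $x_3=0$.* If $(\beta_1,\beta_2,0)\in Y(v,w)$, then (6.2) gives $f'-\beta_1-\beta_2f\ll R^{-3}$. So $f$ belongs to
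$$F_R=\{f:\ \operatorname{dist}\bigl((f,\beta_1+\beta_2f),\Gamma\bigr)\le C'R^{-3}\}.$$
For large $C'$ this set is a union of $R^3\operatorname{vol}F_R$ balls of radius $R^{-3}$. As in (2.1), the pairs $(v,w)$ in question have volume $\ll\operatorname{vol}F_R$. This tends to zero unless the line $f'=\beta_1+\beta_2f$ meets $\Gamma$ in a set of positive length. There are only countably many such lines.

Each lattice has finitely many points in a fixed ball. So (6.3) and dominated convergence show that, for one of these lines, $\nu_2\{(\beta_1,\beta_2,0)\in\Lambda\}>0$. By (S2), the subgroup $\{(v,w)\in\Lambda^2:\beta_1v+\beta_2w\in\Lambda\}$ has finite index with positive probability. It then contains nonzero elements $(v,0)$ and $(0,w)$. As there are no collinear pairs, $\beta_1,\beta_2\in\mathbb F$. This contradicts the independence of $1,f,f'$ on $\Gamma$. $\square$

Theorem 1.1 is proved.

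## 7. Vector bundles on curves

**7.1. Invariance and tightness.** A projective module over a Dedekind domain is determined by its rank and determinant. So the lattices attached to $(\Sigma,x,t,\mathcal L)$ form a single orbit of the group $\{g\in\mathrm{GL}_n(K):|\det g|=1\}$. The stabilizers are discrete, and the orbit has finite invariant measure by reduction theory [Ha]. The $\mathrm{GL}_n(O)$-orbit corresponding to $\mathcal E$ has mass proportional to $1/\#\operatorname{Aut}\mathcal E$. Hence the laws $\mu^{(i)}$ of Theorem 1.4 are $G$-invariant.

Apply (S1) to $\Lambda$ and $\Lambda^\perp$. We get $\mu^{(i)}(\mathcal K_r)\ge1-Cq^{-nr}$, uniformly in $i$. So the sequence is tight, and its limit points are $G$-invariant probability measures on $\mathbf{Gr}^\alpha$.

For a rational function $f\ne0$ on $\Sigma$, let $D_f$ be its divisor of poles outside $x$. Then $\Lambda_f$ is the lattice of $\mathcal E(-D_f)$, so
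$$\operatorname{Dim}\Lambda_f=\alpha-n\deg D_f.\tag{7.1}$$

**7.2. Large gonality.** Let the gonalities $\gamma_i$ tend to infinity. Fix $e$ and a compact ball $J\subset K\setminus\mathbb F$. Let $U_\rho$ be the open set of lattices containing $v,w$ with
$$q^{-e}\le|v|\le q^e,\qquad|w-fv|\le\rho\quad\text{for some }f\in J.$$
By (S1), independent pairs contribute $\ll\rho^{n-1}$ to $\mu^{(i)}(U_\rho)$.

For small $\rho$, a dependent pair has the form $(v,fv)$, where $f\in J$ is a nonconstant rational function on $\Sigma_i$. Its pole at $x_i$ has bounded order. By (7.1) and (S1) applied to $\Lambda_f$, each such $f$ contributes $\ll q^{-n\deg f}$. Two distinct functions of degree $\delta$ differ by a function of degree at most $2\delta$, so they are not congruent modulo $t^{2\delta+1}$. Thus $J$ contains $\ll q^{2\delta}$ of them. Altogether, uniformly in $i$,
$$\mu^{(i)}(U_\rho)\ll\rho^{n-1}+\sum_{\delta\ge\gamma_i}q^{(2-n)\delta}.$$

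Let $i\to\infty$ and then $\rho\to0$. Countably many choices of $e,J$ cover all collinear pairs, so under any limit measure such pairs almost surely do not occur. By Corollary 1.3, $\mu^{(i)}\to\mu_\alpha$. The function $\dim(\Lambda\cap O^n)$ is locally constant on $\mathbf{Gr}$, so Lemma 3.1 gives (1.1).

**7.3. Bounded gonality.** Suppose that along a subsequence there are nonconstant functions $f_i$ on $\Sigma_i$ of degree at most $\delta$. After a linear-fractional change, $f_i$ has a pole at $x_i$. Then $q\le|f_i|\le q^\delta$, and we may assume $f_i\to f\in K\setminus\mathbb F$.

By (7.1), $\Lambda_{f_i}$ has a nonzero vector in a fixed ball $B_e$. Choose $r$ with $\mu^{(i)}(\mathcal K_r)\ge1/2$ for all $i$. The set of pairs $(\Lambda,f')$ with $\Lambda\in\mathcal K_r$, $q\le|f'|\le q^\delta$ and $\Lambda_{f'}\cap B_e\ne0$ is closed. So under any limit measure of the subsequence, a collinear pair $(v,fv)$ occurs with probability at least $1/2$. Such a measure is not $\mu_\alpha$. Theorem 1.4 is proved. $\square$
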